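\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
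\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\title[Ordinary coherent cohomology in singular weights]{Ordinary coherent cohomology of unitary Shimura varieties in singular weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The integral Hecke operators of Fakhruddin and Pilloni cut out an ordinary part in the coherent cohomology of the smooth model of a compact unitary Shimura variety. We show that this ordinary part, torsion included, is concentrated in the degrees to which tempered representations contribute. The signature is arbitrary, and the weight $\kappa$ may lie on any number of walls, provided that $\kappa+\rho$ does not pair to $\pm1$ with a non-compact coroot. Finitely many split primes are excluded, independently of the weight and the tame level. This proves the ordinary case of the vanishing predicted by Calegari and Geraghty for these weights.
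\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the torsion in the coherent cohomology of Shimura varieties in singular weights.

The method can already be seen on a Shimura curve $X$ in characteristic $p$. The de Rham bundle $\cD$ has rank two and carries two filtrations, the Hodge filtration and the conjugate filtration:
$$0\to\omega\to\cD\to\omega^{-1}\to0,\qquad 0\to\omega^{-p}\to\cD\to\omega^{p}\to0 .$$
Let $k\geq3$. The normalized operator $T_p$ of weight $k-1$, combined with the action of isogenies on $\cD$, acts on the cohomology of $\cD\otimes\omega^{k-1}$. It respects both filtrations, and it is zero on the graded pieces $\omega^{k-2}$ and $\omega^{k-1-p}$. If $e$ denotes the ordinary projector, it follows that
$$e\HH^i(X,\omega^k)\simeq e\HH^i(X,\cD\otimes\omega^{k-1})\simeq e\HH^i(X,\omega^{k+p-1}).$$
By iteration and Serre vanishing, $e\HH^1(X,\omega^k)=0$. On the curve the composite map is the Hasse invariant and the result is classical. But the argument does not use a map between the two outer bundles. It therefore survives in higher rank, in all the Weyl chambers where no such map is available.

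\bigskip

Let $L$ be a CM field with maximal totally real subfield $F$, and let $G$ be the similitude group of an anisotropic hermitian space of dimension $n$ over $L$, with any signatures. Let $p$ be a prime of good reduction such that all primes $\fp\mid p$ of $F$ split in $L$. Let $\fX$ be the smooth projective model of the Shimura variety over $\ocal=W(\overline{\FF}_p)$, with special fibre $X$. Each weight $\kappa$ gives an automorphic vector bundle $\cV_\kappa$. Let $q_0$ be the number of positive non-compact roots $\gamma$ with $\langle\kappa+\rho,\gamma^\vee\rangle<0$, and let $l_0$ be the number with $\langle\kappa+\rho,\gamma^\vee\rangle=0$. The weight is called singular if $l_0>0$. These are the weights in which the weakly regular, non-regular automorphic representations of \cite[\S 9]{FP} are realized.

Over $\C$, tempered representations contribute to the cohomology of $\cV_\kappa$ only in the degrees $q_0,\dots,q_0+l_0$ \cite{Harris}. Calegari and Geraghty \cite{CG18,CG20} predict that the same holds for torsion classes after a suitable localization. This is one of the main hypotheses of their extension of the Taylor--Wiles method.

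Fakhruddin and Pilloni \cite[Theorem 1.3]{FP} constructed normalized Hecke operators $T_{\fp,i}$ on $\RG(\fX,\cV_\kappa)$. Let $e$ be the ordinary projector attached to their product.

\begin{thm}[Theorem \ref{thm-main} and Lemma \ref{lem-adapted}]\label{thm-intro}
There is a finite set of primes $S$, depending only on the PEL datum, with the following property. Let $p\notin S$, let the tame level be any neat level, and let $\kappa$ be a weight such that $\langle\kappa+\rho,\gamma^\vee\rangle\neq\pm1$ for all non-compact roots $\gamma$. Then $e\RG(\fX,\cV_\kappa)$ is represented by a complex of finite free $\ocal$-modules placed in the degrees $q_0,\dots,q_0+l_0$.
\end{thm}

There is no bound on $l_0$, and no bound on $\kappa$ in terms of $p$. Theorem \ref{thm-main} is stronger in two ways. It only asks for ordinarity with respect to some of the $T_{\fp,i}$. It also allows the value $\pm1$ at one embedding when this is compensated at another embedding above the same prime $\fp$.

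The geometric input is the following weight shifting theorem, which needs no restriction to $p\notin S$. For each embedding $\tau$, arrange the $n$ coordinates of $\kappa+\rho$ at $\tau$ in increasing order, and let $g_{j,\tau}$ be the difference between the $(j+1)$-st and the $j$-th. Let $\sigma$ be the Frobenius of $\ocal$.

\begin{thm}[Theorem \ref{thm-shift}]\label{thm-intro-shift}
Assume that $g_{j,\tau}\geq2$. Consider the operation on weights which lowers $g_{j,\tau}$ by $1$ and raises $g_{j,\sigma^{-1}\tau}$ by $p$.
\begin{enumerate}
\item If $g_{j,\sigma^{-1}\tau}>0$, it produces one weight $\kappa'$, and $e\HH^i(X,\cV_\kappa)\simeq e\HH^i(X,\cV_{\kappa'})$ for all $i$.
\item If $g_{j,\sigma^{-1}\tau}=0$, it produces two weights $\kappa^\pm$, one on each side of a wall containing $\kappa$, and there is a long exact sequence
$$\cdots\to e\HH^i(X,\cV_{\kappa^-})\to e\HH^i(X,\cV_\kappa)\to e\HH^i(X,\cV_{\kappa^+})\to e\HH^{i+1}(X,\cV_{\kappa^-})\to\cdots$$
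\end{enumerate}
\end{thm}

In two important cases the set $S$ is not needed.

\begin{thm}[Corollary \ref{coro-small}]
Let $p$ be odd and totally split in $L$, and let $\kappa$ be as in Theorem \ref{thm-intro}. The conclusion of that theorem holds if $q_0=0$ (holomorphic discrete series and their limits), or if the hermitian domain is a product of balls.
\end{thm}

\begin{rem}
Some condition on the values $\pm1$ is necessary. For the trivial bundle one has $q_0=\dim X$, and the constant functions are ordinary.
\end{rem}

\begin{rem}
These results fall short of the full prediction of Calegari and Geraghty. They concern the ordinary part on compact varieties, and the set $S$ is not explicit. The excluded weights, for which one would also have to localize away from the non-tempered spectrum, include those attached to abelian varieties when $n\geq3$.
\end{rem}

Let us compare with earlier work. Lan and Suh \cite{LS} prove torsion vanishing without ordinarity, for weights which are sufficiently regular and small with respect to $p$. In degree $0$ and large weight, independence of the weight is part of Hida's control theorem \cite{Hida}. For $\mathrm{GSp}_4$, Pilloni \cite{Pilloni} and Boxer, Calegari, Gee and Pilloni \cite{BCGP} obtain ordinary complexes of the expected length in singular weights, by replacing the Shimura variety with a cover of an open subset. Higher Hida theory in regular weights is developed for Siegel varieties in \cite{LPSZ,BPHida}. After inverting $p$, Boxer and Pilloni \cite{BPColeman} prove vanishing outside the tempered range for classes of small slope. To our knowledge, the sharp range for the torsion on the model $\fX$ itself was not known in singular weights and general signature.

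Two ideas in the proof have well known antecedents. The use of two filtrations to reach the range of Serre vanishing goes back to the proof of Kodaira vanishing in \cite{DI}. Here a Hecke operator takes the place of the degeneration of a spectral sequence. The passage from characteristic $0$ to almost all $p$ in \S\ref{sect-large} is an argument of Arapura \cite{Arapura} and Totaro \cite{Totaro}.

\subsection{Organisation of the paper}
Section \ref{sect-unitary} fixes notation and recalls the operators of \cite{FP}. Section \ref{sect-hecke} describes their reductions modulo $p$ through their values at generic points. Section \ref{sect-filtrations} proves the weight shifting theorem, and Section \ref{sect-large} proves a vanishing theorem for certain large weights. The two are combined in Section \ref{sect-main}. The last section treats small primes.

\section{Unitary Shimura varieties}\label{sect-unitary}

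\subsection{Integral model}
Fix an anisotropic hermitian space of dimension $n\geq2$ over $L$, for instance one which is definite at some real place of $F$, and an $\ocal_L$-lattice in it. Let $E'$ be the Galois closure of $L$. Throughout, $p$ is a prime which is unramified in $L$, at which the lattice is self dual, and such that every prime $\fp\mid p$ of $F$ splits in $L$. Put $\FF=\overline{\FF}_p$ and $\ocal=W(\FF)$, and fix an embedding $E'\to\ocal[1/p]$.

For a neat tame level $K^p$, let $\fX$ be the PEL moduli scheme over $\ocal$ with hyperspecial level at $p$. It is smooth, and it is projective because the hermitian space is anisotropic \cite{Lan}. Let $X$ be its special fibre and $A$ the universal abelian scheme.

Choose a prime $\mathfrak P$ of $L$ above each $\fp$, and put $\cG_\fp=A[\mathfrak P^\infty]$. Let $I_\fp$ be the set of embeddings $\ocal_{L,\mathfrak P}\to\ocal$. It is permuted cyclically by $\sigma$. The union $I$ of the sets $I_\fp$ is a CM type. For $\tau\in I$, the $\tau$-part $\cD_\tau$ of $\mathcal H^1_{dR}(A/\fX)$ has rank $n$. We write its Hodge filtration as
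$$0\to\cA_\tau\to\cD_\tau\to\cB_\tau\to0 .$$
Let $a_\tau$ and $b_\tau$ be the ranks of $\cA_\tau$ and $\cB_\tau$. The dimension of $X$ is $d=\sum_\tau a_\tau b_\tau$.

\subsection{Weights}
Let $M=\prod_\tau\mathrm{GL}_{a_\tau}\times\mathrm{GL}_{b_\tau}$. The bundles $\cA_\tau$ and $\cB_\tau$ define an $M$-torsor on $\fX$, so a representation $V$ of $M$ defines a vector bundle $\cV$. The similitude character only changes the normalization of Hecke operators, and we omit it.

A weight of $M$ is written $\kappa=(\alpha_{1,\tau},\dots,\alpha_{a_\tau,\tau};\beta_{1,\tau},\dots,\beta_{b_\tau,\tau})_\tau$. It will be convenient to call $\kappa$ \emph{dominant} if the sequences $\alpha_{\bullet,\tau}$ and $\beta_{\bullet,\tau}$ are \emph{non-decreasing}. In that case $V_\kappa$ denotes the induced module of highest weight $\kappa$, realized as sections of a line bundle on the flag variety of $M$. Thus $(0,\dots,0,1;0,\dots,0)$ at $\tau$ gives $\cA_\tau$. Put
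$$x_{k,\tau}=\alpha_{k,\tau}+k,\qquad y_{l,\tau}=\beta_{l,\tau}+l+a_\tau .$$
Up to a common shift these are the coordinates of $\kappa+\rho$. The pairings of $\kappa+\rho$ with the positive non-compact coroots are the differences $x_{k,\tau}-y_{l,\tau}$. Hence
$$q_0=\#\{(\tau,k,l):x_{k,\tau}<y_{l,\tau}\},\qquad l_0=\#\{(\tau,k,l):x_{k,\tau}=y_{l,\tau}\}.$$

The sequences $x_{\bullet,\tau}$ and $y_{\bullet,\tau}$ are strictly increasing. Merge them into one sequence $h_{1,\tau}\leq\dots\leq h_{n,\tau}$, and define the \emph{gaps}
$$g_{j,\tau}=h_{j+1,\tau}-h_{j,\tau}\qquad(1\leq j\leq n-1).$$

A \emph{pair of size $j$ at $\tau$} is a pair of integers $(s,t)$ with $0\leq s\leq a_\tau$, $0\leq t\leq b_\tau$ and $s+t=j$. It is \emph{minimal} for $\kappa$ if
$$x_{1,\tau}+\dots+x_{s,\tau}+y_{1,\tau}+\dots+y_{t,\tau}=h_{1,\tau}+\dots+h_{j,\tau}.$$
There is one minimal pair of size $j$ if $g_{j,\tau}>0$, and there are two if $g_{j,\tau}=0$.

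To a pair $(s,t)$ at $\tau$ we attach a cocharacter and a dominant weight of $M$, both trivial away from $\tau$:
$$\nu_{\tau,s,t}=(1^s,0^{a_\tau-s};1^t,0^{b_\tau-t}),\qquad \varpi_{\tau,s,t}=(0^s,1^{a_\tau-s};0^t,1^{b_\tau-t}).$$
If $(s,t)$ is minimal of size $j$ and $c\geq0$, then adding $c\varpi_{\tau,s,t}$ to $\kappa$ raises $h_{j+1,\tau},\dots,h_{n,\tau}$ by $c$. It raises $g_{j,\tau}$ by $c$ and changes no other gap.

We say that a representation $V$ of $M$ is \emph{bounded by} $\kappa$ if
$$\langle\mu,\nu_{\tau,s,t}\rangle\geq\langle\kappa,\nu_{\tau,s,t}\rangle$$
for all weights $\mu$ of $V$ and all $(\tau,s,t)$. The representation $V_\kappa$ is bounded by $\kappa$.

\subsection{Hecke correspondences}\label{sect-corr}
Let $\Sigma$ be the set of $u=(\fp,i)$ with $\fp\mid p$ and $1\leq i\leq n-1$. For $u\in\Sigma$, let $p_1,p_2:\fC_u\to\fX$ be the parahoric model of the $i$-th minuscule Hecke correspondence at $\fp$, and let $C_u$ be its special fibre. The universal isogeny induces maps
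$$\phi_\tau:p_2^\star\cD_\tau\to p_1^\star\cD_\tau$$
which respect the Hodge filtrations. We use the following facts.
\begin{enumerate}
\item The scheme $\fC_u$ is projective and flat over $\ocal$ of relative dimension $d$. It is Cohen--Macaulay, and $C_u$ is reduced (\cite{Gortz,He}; see \cite[\S 8]{FP}).
\item If $\tau\in I_\fp$, then $\phi_\tau$ is locally given by the matrix $\mathrm{diag}(p1_i,1_{n-i})$. Otherwise $\phi_\tau$ is an isomorphism.
\item The complex $\omega_u=p_1^!\ocal_{\fX}$ is a Cohen--Macaulay sheaf, flat over $\ocal$, whose formation commutes with reduction modulo $p$. It has a section $\Theta$, the fundamental class, which equals $\det(\mathrm dp_1)$ on the smooth locus \cite[\S 2]{FP}.
\end{enumerate}

Let $\xi$ be a generic point of $C_u$. The local ring of $\fC_u$ at $\xi$ is a discrete valuation ring with uniformizer $p$. Over it, the maps induced by $\phi_\tau$ on $\cA_\tau$ and $\cB_\tau$ have elementary divisors $1$ and $p$. Let $s_\tau(\xi)$ and $t_\tau(\xi)$ be the multiplicities of $p$. They form a pair of size $i$ if $\tau\in I_\fp$, and they vanish otherwise. Put
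$$\nu_\xi=\sum_\tau\nu_{\tau,s_\tau(\xi),t_\tau(\xi)},\qquad c_\xi=\sum_\tau t_\tau(\xi)\big(a_\tau-s_\tau(\xi)\big).$$
We fix trivializations at $\xi$ of the two pullbacks of the $M$-torsor in which the graded map $\mathrm{gr}\,\phi$ equals $\nu_\xi(p)$. The last fact we need is the local model computation of \cite[Proposition 8.3]{FP}.
\begin{enumerate}
\item[(4)] Modulo $p$, the map $\mathrm dp_1$ has corank $c_\xi$ at $\xi$. Hence $\Theta$ is divisible by $p^{c_\xi}$ at $\xi$.
\end{enumerate}
We denote by $\theta_\xi$ the reduction of $p^{-c_\xi}\Theta$ at $\xi$.

\subsection{The normalized operators}\label{sect-normalized}
For $\kappa$ dominant, put
$$v_\xi(\kappa)=\langle\kappa,\nu_\xi\rangle+c_\xi,\qquad m_u(\kappa)=\sum_{\tau\in I_\fp}\Big(h_{1,\tau}+\dots+h_{i,\tau}-\tbinom{i+1}{2}\Big).$$
If $s+t=i$, then $\sum_{k\leq s}k+\sum_{l\leq t}(l+a)=t(a-s)+\binom{i+1}{2}$. Therefore
$$v_\xi(\kappa)=\sum_{\tau\in I_\fp}\Big(\sum_{k\leq s_\tau(\xi)}x_{k,\tau}+\sum_{l\leq t_\tau(\xi)}y_{l,\tau}-\tbinom{i+1}{2}\Big)\geq m_u(\kappa).$$
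We call $\xi$ \emph{minimal} for $\kappa$ if equality holds. This means that $(s_\tau(\xi),t_\tau(\xi))$ is a minimal pair for all $\tau\in I_\fp$.

Consider the map, defined after inverting $p$,
\begin{equation}\label{eq-kernel}
p^{-m_u(\kappa)}\,V_\kappa(\mathrm{gr}\,\phi)\otimes\Theta:\ p_2^\star\cV_\kappa\to p_1^\star\cV_\kappa\otimes\omega_u=p_1^!\cV_\kappa .
\end{equation}
At $\xi$ it is divisible by $p^{v_\xi(\kappa)-m_u(\kappa)}$. So it is regular in codimension one, and hence everywhere, because $\omega_u$ is Cohen--Macaulay. It induces an endomorphism $T_u$ of $\RG(\fX,\cV_\kappa)$. This is the operator $T_{\fp,i}$ of \cite[\S\S 7--8]{FP}, written in our coordinates.

For $J\subset\Sigma$, let $T_J$ be the product of the $T_u$ for $u\in J$, in some fixed order. The $\ocal$-algebra generated by $T_J$ is finite. Let $e_J$ be the idempotent of its largest factor in which $T_J$ is invertible, and put $e=e_\Sigma$. We will not need the operators $T_u$ to commute.

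\section{Hecke bundles on the special fibre}\label{sect-hecke}

In this section and the next, representations of $M$ are over $\FF$ and bundles are on $X$, unless we say otherwise. The restriction of $\omega_u$ to $C_u$ is still denoted by $\omega_u$.

\subsection{Definition}
\begin{defi}
A Hecke bundle is a vector bundle $\cF$ on $X$ together with maps $t_u:p_2^\star\cF\to p_1^\star\cF\otimes\omega_u$ on $C_u$, for all $u\in\Sigma$. It is $u$-null if $t_u=0$. A morphism of Hecke bundles is a $u$-equivalence if it has locally constant rank and its kernel and cokernel are successive extensions of $u$-null Hecke bundles.
\end{defi}

The sheaf $\omega_u$ is Cohen--Macaulay with support $C_u$. A map from a vector bundle to the tensor product of $\omega_u$ with a vector bundle is therefore determined by its values at the generic points $\xi$.

The maps $t_u$ induce operators $T_u$ on the finite dimensional spaces $\HH^i(X,\cF)$, compatibly with long exact sequences. We define $e_J$ as before. It is an exact functor on finite dimensional spaces with an action of $T_J$. If $u\in J$, then $T_J$ is zero on the cohomology of a $u$-null bundle. This gives the following lemma.

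\begin{lem}\label{lem-equiv}
If $u\in J$, a $u$-equivalence induces isomorphisms on all the groups $e_J\HH^i(X,-)$. \qed
\end{lem}

Suppose that a vector bundle $\cE$ is equipped with maps $\epsilon_u:p_2^\star\cE\to p_1^\star\cE$. For a Hecke bundle $\cF$, the maps $\epsilon_u\otimes t_u$ make $\cE\otimes\cF$ a Hecke bundle. We call this the \emph{product structure}. Tensoring with $\cE$ preserves $u$-equivalences.

\subsection{Admissible representations}
Let $V$ be bounded by $\kappa$. For a generic point $\xi$ of some $C_u$, let $\pr_\xi:V\to V$ be the projector onto the sum of the weight spaces $V^\mu$ with $\langle\mu,\nu_\xi\rangle=\langle\kappa,\nu_\xi\rangle$.

\begin{defi}
The representation $V$ is $\kappa$-admissible if it is bounded by $\kappa$ and $\cV$ has a structure of Hecke bundle whose value at each $\xi$, in the fixed trivializations, is
\begin{equation}\label{eq-generic}
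t_{u,\xi}=\begin{cases}\pr_\xi\otimes\theta_\xi&\text{if $\xi$ is minimal for $\kappa$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
\end{defi}

Such a structure is unique. The reduction of \eqref{eq-kernel} satisfies \eqref{eq-generic}. So $V_\kappa$ is $\kappa$-admissible, and the resulting operators are the reductions of those of \S\ref{sect-normalized}.

\begin{lem}\label{lem-admissible}
Subrepresentations and quotients of a $\kappa$-admissible representation are $\kappa$-admissible. Every $M$-linear map between $\kappa$-admissible representations induces a morphism of Hecke bundles.
\end{lem}

\begin{proof}
The projectors $\pr_\xi$ commute with $M$-linear maps, which proves the second assertion. Let $V'\subset V$. The map $p_2^\star\cV'\to p_1^\star(\cV/\cV')\otimes\omega_u$ induced by $t_u$ vanishes at all generic points, so it vanishes. Thus $t_u$ passes to $\cV'$ and to $\cV/\cV'$, where it still satisfies \eqref{eq-generic}.
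\end{proof}

\section{The Hodge and conjugate filtrations}\label{sect-filtrations}

Fix $(\fp,j)\in\Sigma$.

\subsection{The Hodge filtration}
For $\tau\in I_\fp$ let $\cE_\tau=\bigwedge^{n-j}\cD_\tau$, first viewed on $\fX$. For $u=(\fq,i)\in\Sigma$, put $r_u=\max(0,i-j)$ if $\fq=\fp$, and $r_u=0$ otherwise. By \S\ref{sect-corr}(2), the map
$$\epsilon_{u,\tau}=p^{-r_u}\textstyle\bigwedge^{n-j}\phi_\tau:\ p_2^\star\cE_\tau\to p_1^\star\cE_\tau$$
is regular on $\fC_u$. It respects the Hodge filtration of $\cE_\tau$, because it does so on the generic fibre. The graded pieces of this filtration are indexed by the pairs $(s,t)$ of size $j$ at $\tau$:
$$\cW_{\tau,s,t}=\textstyle\bigwedge^{a_\tau-s}\cA_\tau\otimes\bigwedge^{b_\tau-t}\cB_\tau .$$
The piece with smallest $s$ is a subbundle. The corresponding representation is $W_{\tau,s,t}=V_{\varpi_{\tau,s,t}}$.

We now reduce modulo $p$. Fix $(\tau,s,t)$ and drop it from the notation $W$, $\cW$, $\varpi$, $\nu$. Let $\Fr$ denote the absolute Frobenius. For $c=p^N$ with $N\geq0$, let $W^{(c)}$ be the $N$-th Frobenius twist of $W$. Its bundle $\cW^{(c)}$ is the pullback of $\cW$ by $\Fr^N$. We equip it with the pullbacks by $\Fr^N$ of the maps induced by the $\epsilon_{u,\tau}$ on $\cW$.

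\begin{lem}\label{lem-twist}
Let $\lambda$ be dominant and let $V$ be $\lambda$-admissible. Give $\cW^{(c)}\otimes\cV$ the product structure.
\begin{enumerate}
\item If $(s,t)$ is not minimal for $\lambda$, then $\cW^{(c)}\otimes\cV$ is $(\fp,j)$-null.
\item If $(s,t)$ is minimal for $\lambda$, then $W^{(c)}\otimes V$ is $(\lambda+c\varpi)$-admissible, and its structure \eqref{eq-generic} is the product structure.
\item In case $(2)$, the multiplication map $W^{(c)}\otimes V_\lambda\to V_{\lambda+c\varpi}$, $w\otimes f\mapsto w^cf$, induces a $(\fp,j)$-equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi$ be a generic point of $C_u$. At $\xi$, the map induced by $\epsilon_{u,\tau}$ on $\cW$ is the reduction of $p^{-r_u}W(\nu_\xi(p))$. For every weight $\mu$ of $W$ we have
\begin{equation}\label{eq-ineq}
\langle\mu,\nu_\xi\rangle\geq\langle\varpi,\nu_\xi\rangle=\max(0,s_\tau(\xi)-s)+\max(0,t_\tau(\xi)-t)\geq r_u .
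\end{equation}
So this map is zero if $\langle\varpi,\nu_\xi\rangle>r_u$. Otherwise it is the projector onto the weights $\mu$ with $\langle\mu,\nu_\xi\rangle=\langle\varpi,\nu_\xi\rangle$. The map on $\cW^{(c)}$ has the same description, with all weights multiplied by $c$.

(1) Take $u=(\fp,j)$, so that $r_u=0$. If $\xi$ is not minimal for $\lambda$, then $t_{u,\xi}=0$ on $\cV$. If $\xi$ is minimal, then $(s_\tau(\xi),t_\tau(\xi))$ and $(s,t)$ are distinct pairs of the same size. Hence $\langle\varpi,\nu_\xi\rangle>0$ by \eqref{eq-ineq}, and the map on $\cW^{(c)}$ is zero at $\xi$.

(2) Put $\kappa=\lambda+c\varpi$. The tensor product is bounded by $\kappa$. Since $(s,t)$ is minimal, the passage from $\lambda$ to $\kappa$ raises $h_{j+1,\tau},\dots,h_{n,\tau}$ by $c$. Thus
$$m_u(\kappa)=m_u(\lambda)+cr_u,\qquad v_\xi(\kappa)=v_\xi(\lambda)+c\langle\varpi,\nu_\xi\rangle .$$
It follows that $\xi$ is minimal for $\kappa$ if and only if it is minimal for $\lambda$ and $\langle\varpi,\nu_\xi\rangle=r_u$. In that case the tensor product of the two projectors is $\pr_\xi$. In every other case one of the two factors vanishes.

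(3) Let $M_\nu$ be the centralizer of $\nu$ in $M$. For a dominant weight $\eta$, call \emph{face} of $V_\eta$ the sum of the weight spaces $V_\eta^\mu$ with $\langle\mu-\eta,\nu\rangle=0$. Restriction of sections to the flag variety of $M_\nu$ identifies the face with the induced module of $M_\nu$ of highest weight $\eta$ \cite[II.5.21]{Jantzen}. The weight $\varpi$ is a character of $M_\nu$, so the face of $W$ is spanned by one section, which vanishes nowhere on this flag variety. Multiplication by the $c$-th power of that section is an isomorphism from the face of $V_\lambda$ to the face of $V_\kappa$.

Consequently every weight $\mu$ of the kernel or cokernel of the multiplication map satisfies $\langle\mu-\kappa,\nu\rangle>0$. The kernel and cokernel are $\kappa$-admissible by (2) and Lemma \ref{lem-admissible}. Since $g_{j,\tau}(\kappa)\geq c>0$, the only minimal pair of size $j$ for $\kappa$ at $\tau$ is $(s,t)$. If $\xi$ is a generic point of $C_{\fp,j}$ which is minimal for $\kappa$, the $\tau$-component of $\nu_\xi$ is therefore $\nu$. Hence $\pr_\xi=0$ on the kernel and the cokernel, and both are $(\fp,j)$-null.
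\end{proof}

\subsection{The conjugate filtration}
Let $\tau\in I_\fp$ and $\tau'=\sigma^{-1}\tau$. On $X$, Frobenius and Verschiebung give an exact sequence
$$0\to\Fr^\star\cB_{\tau'}\to\cD_\tau\to\Fr^\star\cA_{\tau'}\to0 .$$
It induces the conjugate filtration of $\cE_\tau$. The graded pieces are the $\cW^{(p)}_{\tau',s,t}$, where $(s,t)$ runs over the pairs of size $j$ at $\tau'$. Now the piece with largest $s$ is a subbundle.

The next lemma requires an argument because the definition of $\epsilon_{u,\tau}$ involves a division by $p^{r_u}$.

\begin{lem}\label{lem-conjugate}
On $C_u$, the map $\epsilon_{u,\tau}$ respects the conjugate filtration. On $\cW^{(p)}_{\tau',s,t}$ it induces the pullback by $\Fr$ of the map induced by $\epsilon_{u,\tau'}$ on $\cW_{\tau',s,t}$.
\end{lem}

\begin{proof}
As $C_u$ is reduced, it is enough to check this at its smooth $\FF$-points. Such a point lifts to an $\ocal$-point of $\fC_u$. There $\phi$ becomes a map of Dieudonn\'e modules $D^2\to D^1$. It commutes with the $\sigma$-linear Frobenius maps $\Phi:D^h_{\tau'}\to D^h_\tau$, where $h=1,2$.

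Put $a=a_{\tau'}$. Choose a basis $f_1,\dots,f_n$ of $D^h_{\tau'}$ whose first $a$ vectors span the Hodge filtration of the lift. Then
$$p^{-1}\Phi f_1,\ \dots,\ p^{-1}\Phi f_a,\ \Phi f_{a+1},\ \dots,\ \Phi f_n$$
is a basis of $D^h_\tau$. Its reduction is adapted to the conjugate filtration, and on the graded pieces it gives the Frobenius pullbacks of the $f_k$. In these bases
$$\phi_\tau=\Delta\,\sigma(\phi_{\tau'})\,\Delta^{-1},\qquad\Delta=\mathrm{diag}(p1_a,1_{n-a}).$$
The same relation holds between $\epsilon_{u,\tau}$ and $\epsilon_{u,\tau'}$, where $\Delta$ now acts on the block indexed by $(s,t)$ through $p^{a-s}$.

The matrix of $\epsilon_{u,\tau'}$ is integral and respects the Hodge filtration. So its non-zero off-diagonal blocks go from an index $s$ to a smaller index. Conjugation by $\Delta$ multiplies these blocks by positive powers of $p$ and fixes the diagonal blocks. Modulo $p$, the matrix of $\epsilon_{u,\tau}$ is therefore block diagonal, and its blocks are the images under $\sigma$ of the diagonal blocks of $\epsilon_{u,\tau'}$.
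\end{proof}

\subsection{Weight shifting}
Let $\kappa$ be dominant and let $\tau\in I_\fp$ satisfy $g_{j,\tau}(\kappa)\geq2$. Let $(s,t)$ be the minimal pair of size $j$ at $\tau$, and put
$$\lambda=\kappa-\varpi_{\tau,s,t}.$$
The sequences $x_{\bullet,\tau}$ and $y_{\bullet,\tau}$ of $\lambda$ are still strictly increasing, so $\lambda$ is dominant. Moreover $g_{j,\tau}(\lambda)\geq1$, and $(s,t)$ is the only minimal pair of size $j$ for $\lambda$ at $\tau$.

\begin{thm}\label{thm-shift}
Let $J\subset\Sigma$ contain $(\fp,j)$, and let $\tau'=\sigma^{-1}\tau$.
\begin{enumerate}
\item Assume that $g_{j,\tau'}(\lambda)>0$. Let $(s',t')$ be the minimal pair of size $j$ for $\lambda$ at $\tau'$, and put $\kappa'=\lambda+p\varpi_{\tau',s',t'}$. Then for all $i$,
$$e_J\HH^i(X,\cV_\kappa)\simeq e_J\HH^i(X,\cV_{\kappa'}).$$
\item Assume that $g_{j,\tau'}(\lambda)=0$. Let $(k,l-1)$ and $(k-1,l)$ be the two minimal pairs of size $j$ at $\tau'$. Put $\kappa^-=\lambda+p\varpi_{\tau',k,l-1}$ and $\kappa^+=\lambda+p\varpi_{\tau',k-1,l}$. Then there is a long exact sequence
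$$\cdots\to e_J\HH^i(X,\cV_{\kappa^-})\to e_J\HH^i(X,\cV_\kappa)\to e_J\HH^i(X,\cV_{\kappa^+})\to e_J\HH^{i+1}(X,\cV_{\kappa^-})\to\cdots$$
\end{enumerate}
All the maps commute with the Hecke operators away from $p$.
\end{thm}

\begin{proof}
Give $\cE_\tau\otimes\cV_\lambda$ the product structure. Its Hodge filtration consists of Hecke subbundles. By Lemma \ref{lem-twist}(1), all the graded pieces are $(\fp,j)$-null except $\cW_{\tau,s,t}\otimes\cV_\lambda$. Lemmas \ref{lem-twist}(3) and \ref{lem-equiv} then give
$$e_J\HH^i(X,\cE_\tau\otimes\cV_\lambda)\simeq e_J\HH^i(X,\cV_\kappa).$$

By Lemma \ref{lem-conjugate}, the conjugate filtration also consists of Hecke subbundles, and its graded pieces $\cW^{(p)}_{\tau',s',t'}\otimes\cV_\lambda$ carry the product structure. By Lemma \ref{lem-twist}, such a piece is $(\fp,j)$-null unless $(s',t')$ is minimal for $\lambda$. If $(s',t')$ is minimal, the piece has a $(\fp,j)$-equivalence to the bundle of weight $\lambda+p\varpi_{\tau',s',t'}$. One piece remains in case (1), and two adjacent pieces remain in case (2). This gives the isomorphism and the exact sequence.

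All the bundles and maps that we used depend only on the $p$-divisible groups $\cG_\fq$. They are therefore equivariant for prime to $p$ isogenies.
\end{proof}

\section{Vanishing in large weights}\label{sect-large}

This section concerns the whole cohomology and makes no use of Hecke operators.

\subsection{Partial ampleness in almost all characteristics}
The following lemma is a case of the results of \cite{Arapura,Totaro}. We include the proof.

\begin{lem}\label{lem-spread}
Let $Y$ be smooth and projective over $\ocal_{E'}[1/N_0]$, and let $\cL$ be a line bundle on $Y$. Assume that for every vector bundle $\cM$ on $Y_\C$, the groups $\HH^i(Y_\C,\cL^N\otimes\cM)$ vanish for $i>q$ and $N\gg0$. Then for every sufficiently large $N$ there is a finite set of primes outside which the geometric fibres $Y_\FF$ have the following property:
\begin{enumerate}
\item[$(*)$] for every vector bundle $\cM$ on $Y_\FF$ and all sufficiently large multiples $m$ of $[E':\mathbb Q]$, one has $\HH^i(Y_\FF,\cL^{Np^m}\otimes\cM)=0$ for $i>q$.
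\end{enumerate}
Moreover, if $Y'\to Y''$ is a finite \'etale surjection of projective $\FF$-schemes, then $(*)$ holds for a line bundle on $Y''$ if and only if it holds for its pullback to $Y'$.
\end{lem}

\begin{proof}
Let $r$ be the relative dimension of $Y$, and let $\ocal(1)$ be ample. On $Y_{E'}\times Y_{E'}$ choose an exact sequence
$$\mathcal P_{2r}\to\dots\to\mathcal P_0\to\ocal_{\mathrm{diag}}\to0$$
in which $\mathcal P_h$ is a sum of copies of $\ocal(-c_h)\boxtimes\ocal(-c_h)$. Take $c>\max_h c_h$ and twist by $\ocal(-c)\boxtimes\ocal(c)$, which is trivial on the diagonal. The terms become sums of copies of $\ocal(-c-c_h)\boxtimes\ocal(c-c_h)$. Let $N$ be so large that the bundles $\cL^N(-c-c_h)$ have no cohomology above degree $q$ in characteristic $0$. The exact sequence and this vanishing spread out to the fibres at all but finitely many primes.

Such a fibre is defined over $\FF_{p^m}$. Let $\Psi$ be its $p^m$-power Frobenius endomorphism, which is flat. Pull the sequence back by $\mathrm{id}\times\Psi$ and tensor it with $\cL^N\boxtimes\cM$. Its last term becomes $\cL^{Np^m}\otimes\cM$, supported on the transposed graph of $\Psi$. The other terms become sums of copies of
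$$\cL^N(-c-c_h)\boxtimes\cM\big(p^m(c-c_h)\big).$$
For large $m$ these have no cohomology above degree $q$, by Serre vanishing and the K\"unneth formula. So for $i>q$, the group $\HH^i(Y_\FF,\cL^{Np^m}\otimes\cM)$ embeds in the $\HH^{i+2r+1}$ of a coherent sheaf on a scheme of dimension $2r$. It is therefore zero.

Let $\pi:Y'\to Y''$ be a finite \'etale surjection. The property $(*)$ passes from $Y''$ to $Y'$ by the projection formula. For the converse, the trace $\pi_\star\pi^\star\cM\to\cM$ is surjective with locally free kernel, and we conclude by descending induction on $i$.
\end{proof}

\subsection{Application to flag spaces}
For a dominant weight $\delta$ with coordinates $\alpha_{k,\tau}(\delta)$ and $\beta_{l,\tau}(\delta)$, put
\begin{align*}
n^+(\delta)&=\#\{(\tau,k,l):\alpha_{k,\tau}(\delta)>\beta_{l,\tau}(\delta)\},\\
n^-(\delta)&=\#\{(\tau,k,l):\alpha_{k,\tau}(\delta)<\beta_{l,\tau}(\delta)\}.
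\end{align*}

\begin{proposition}\label{prop-large}
There is a finite set of primes $S$, depending only on the PEL datum, with the following property. Let $p\notin S$ and let $K^p$ be neat. Let $\kappa$ and $\delta$ be dominant weights, the coordinates of $\delta$ lying in $[0,n-1]$. Then there is a positive multiple $c$ of $p-1$ such that
$$\HH^i(X,\cV_{\kappa+c\delta})=0\quad\text{unless}\quad n^-(\delta)\leq i\leq d-n^+(\delta).$$
\end{proposition}

\begin{proof}
There are finitely many possibilities for the CM type $I\subset\mathrm{Hom}(L,E')$ and for $\delta$, so we may fix both. Let $Q\subset M$ be the largest standard parabolic subgroup to which $\delta$ extends as a character. Over the Shimura variety of any level we have a flag bundle $\pi:Y\to X$ with fibre $M/Q$, and a relatively ample line bundle $\cL$ with $\pi_\star\cL=\cV_\delta$. Let $\cM_\kappa$ be the bundle on $Y$ attached to the induced module of highest weight $\kappa$ for the Levi quotient of $Q$. By Kempf's vanishing theorem,
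\begin{equation}\label{eq-kempf}
\HH^i(X,\cV_{\kappa+c\delta})=\HH^i(Y,\cM_\kappa\otimes\cL^c)\qquad(c\geq0).
\end{equation}

Fix a principal level $N_0\geq3$ such that the moduli scheme of this level is smooth and projective over $\ocal_{E'}[1/N_0]$. Then $Y$ and $\cL$ are defined over this ring. Let $r$ be the relative dimension of $Y$. The manifold $Y(\C)$ is a finite union of compact quotients of a flag domain. By Griffiths and Schmid \cite[\S 4]{GS}, the curvature of the invariant metric on $\cL$ is diagonal in a basis of root vectors. It is positive along the fibres of $\pi$. On the non-compact root indexed by $(\tau,k,l)$ it has the sign of $\alpha_{k,\tau}(\delta)-\beta_{l,\tau}(\delta)$. Thus the curvature of $\cL$ has $r-d+n^+(\delta)$ positive eigenvalues at every point, and that of $\cL^{-1}$ has $n^-(\delta)$.

By the theorem of Andreotti and Grauert \cite{AG}, a line bundle on a compact manifold of dimension $r$ whose curvature has at least $r-q$ positive eigenvalues everywhere satisfies the hypothesis of Lemma \ref{lem-spread}. So the lemma applies to $\cL$ with $q=d-n^+(\delta)$, and to $\cL^{-1}$ with $q=r-n^-(\delta)$. Choose one $N$ which works for both, and let $S$ contain the two exceptional sets and the primes dividing $N_0$.

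Let $p\notin S$. Any two neat tame levels have a common finite \'etale cover, so $(*)$ holds for $\cL$ and $\cL^{-1}$ at every tame level. Apply it to $\cL$ and $\cM=\cM_\kappa\otimes\cL^{-N}$, and to $\cL^{-1}$ and the Serre dual of $\cM$. For a suitable large $m$, the groups $\HH^i(Y,\cM_\kappa\otimes\cL^{N(p^m-1)})$ vanish for $i>d-n^+(\delta)$ and for $i<n^-(\delta)$. By \eqref{eq-kempf} we may take $c=N(p^m-1)$.
\end{proof}

\section{The main theorem}\label{sect-main}

\subsection{Adapted sets of operators}
\begin{defi}\label{def-adapted}
A subset $J_0\subset\Sigma$ is adapted to a dominant weight $\kappa$ if the following conditions hold.
\begin{enumerate}
\item For each $(\fp,j)\in J_0$ there is $\tau\in I_\fp$ with $g_{j,\tau}\geq2$.
\item Whenever $\tau\in I_\fp$ and $x_{k,\tau}\neq y_{l,\tau}$, there is $(\fp,j)\in J_0$ with
$$\min(x_{k,\tau},y_{l,\tau})\leq h_{j,\tau}<h_{j+1,\tau}\leq\max(x_{k,\tau},y_{l,\tau}).$$
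\end{enumerate}
\end{defi}

\begin{lem}\label{lem-adapted}
If no difference $x_{k,\tau}-y_{l,\tau}$ equals $\pm1$, then there is a set adapted to $\kappa$.
\end{lem}

\begin{proof}
Let $J_0$ be the set of all $(\fp,j)$ which satisfy (1). Fix $\tau$ and suppose that $x_k<y_l$, the other case being symmetric. Let $x$ be the largest of the $x_\bullet$ which is smaller than $y_l$, and let $y$ be the smallest of the $y_\bullet$ which is larger than $x$. Then $x_k\leq x<y\leq y_l$, and no term of either sequence lies strictly between $x$ and $y$. So $(x,y)=(h_j,h_{j+1})$ for some $j$. By hypothesis $y-x\geq2$, and hence $(\fp,j)\in J_0$.
\end{proof}

\subsection{Vanishing of the ordinary part}
\begin{thm}\label{thm-main}
Let $S$ be as in Proposition \ref{prop-large}. Let $p\notin S$, let $K^p$ be neat, and let $J\subset\Sigma$ contain a set adapted to $\kappa$. Then
$$e_J\HH^i(X,\cV_\kappa)=0\quad\text{unless}\quad q_0\leq i\leq q_0+l_0 .$$
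Equivalently, $e_J\RG(\fX,\cV_\kappa)$ is represented by a complex of finite free $\ocal$-modules placed in these degrees.
\end{thm}

\begin{proof}
The complex $e_J\RG(\fX,\cV_\kappa)$ is perfect, and its reduction computes the groups $e_J\HH^i(X,\cV_\kappa)$. The equivalence follows by choosing a minimal representative.

Let $J_0\subset J$ be adapted to $\kappa$, and let $(\fp,j)\in J_0$. Choose $\tau_0\in I_\fp$ with $g_{j,\tau_0}\geq2$. Put $f=\#I_\fp$ and $\tau_h=\sigma^{-h}\tau_0$. Apply Theorem \ref{thm-shift} successively at $\tau_0,\tau_1,\dots,\tau_{f-1}$. This is allowed, because after the step at $\tau_h$ the gap at $(j,\tau_{h+1})$ is at least $p\geq2$. When a step produces two weights, we continue with each of them. Call this sequence of $f$ steps a \emph{turn}. A turn raises $g_{j,\tau}$ by $p-1$ for every $\tau\in I_\fp$, and it changes no other gap.

Perform one turn for each element of $J_0$. We obtain a finite set of weights $\kappa'$. By Theorem \ref{thm-shift}, the group $e_J\HH^i(X,\cV_\kappa)$ vanishes as soon as all the groups $e_J\HH^i(X,\cV_{\kappa'})$ of the same degree vanish. Fix one such $\kappa'$.

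For $(\fp,j)\in J_0$ and $\tau\in I_\fp$ we have $g_{j,\tau}(\kappa')\geq1$. Hence $\kappa'$ has a unique minimal pair $(s_{j,\tau},t_{j,\tau})$ of size $j$ at $\tau$. For fixed $\tau$, both entries of this pair are non-decreasing in $j$. Each step of a turn adds a constant to a tail of a sequence $h_{\bullet,\tau}$, and never closes a positive gap. Therefore, if $g_{j,\tau}(\kappa)>0$, the pair $(s_{j,\tau},t_{j,\tau})$ is also the minimal pair for $\kappa$. Put
$$\delta=\sum_{(\fp,j)\in J_0}\ \sum_{\tau\in I_\fp}\varpi_{\tau,s_{j,\tau},t_{j,\tau}} .$$
This weight is dominant, with coordinates in $[0,n-1]$. All further turns starting from $\kappa'$ involve only case (1) of Theorem \ref{thm-shift}. One turn for each element of $J_0$ adds $(p-1)\delta$ to the weight. Thus
$$e_J\HH^i(X,\cV_{\kappa'})\simeq e_J\HH^i(X,\cV_{\kappa'+c\delta})$$
for every positive multiple $c$ of $p-1$. By Proposition \ref{prop-large}, these groups vanish unless $n^-(\delta)\leq i\leq d-n^+(\delta)$.

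It remains to bound $n^\pm(\delta)$. Suppose that $x_{k,\tau}<y_{l,\tau}$ for the original weight $\kappa$. By Definition \ref{def-adapted}(2) there is $(\fp,j)\in J_0$ with $k\leq s_{j,\tau}$ and $l>t_{j,\tau}$. Consider the contribution of the summand of $\delta$ indexed by $(j',\tau)$ to $\beta_{l,\tau}(\delta)-\alpha_{k,\tau}(\delta)$. It equals $1$ if $j'=j$. It is non-negative if $j'<j$, because then $l>t_{j',\tau}$. It is non-negative if $j'>j$, because then $k\leq s_{j',\tau}$. Hence $\alpha_{k,\tau}(\delta)<\beta_{l,\tau}(\delta)$, and it follows that $n^-(\delta)\geq q_0$.

In the same way, $x_{k,\tau}>y_{l,\tau}$ implies $\alpha_{k,\tau}(\delta)>\beta_{l,\tau}(\delta)$. So $n^+(\delta)\geq d-q_0-l_0$, and the theorem follows.
\end{proof}

\subsection{Consequences}
We keep the hypotheses of Theorem \ref{thm-main}. The first corollary puts the vanishing in the form used for patching in \cite{CG18}.

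\begin{coro}
Let $\fX'\to\fX$ be a Galois cover obtained by shrinking $K^p$, whose group $\Delta$ is a $p$-group. Then $e_J\RG(\fX',\cV_\kappa)$ is represented by a complex of finite free $\ocal[\Delta]$-modules placed in the degrees $q_0,\dots,q_0+l_0$.
\end{coro}

\begin{proof}
The cover is \'etale. So $\RG(\fX',\cV_\kappa)$ is a perfect complex over the local ring $\ocal[\Delta]$ \cite{Nakajima}, and its derived tensor product with $\FF$ is $\RG(X,\cV_\kappa)$. The operator $T_J$ is $\Delta$-equivariant and compatible with this identification. Take a minimal representative of the summand cut out by $e_J$, and apply Theorem \ref{thm-main}.
\end{proof}

\begin{coro}
The module $e_J\HH^{q_0}(\fX,\cV_\kappa)$ is torsion free, and the reduction map $e_J\HH^{q_0+l_0}(\fX,\cV_\kappa)\to e_J\HH^{q_0+l_0}(X,\cV_\kappa)$ is surjective. \qed
\end{coro}

\section{Small primes}\label{sect-small}

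Assume now that $p$ is odd and totally split in $L$. Each set $I_\fp$ then consists of one embedding $\tau$, and we write $\cG_\tau$ for $\cG_\fp$. Let $\kappa$ be a dominant weight such that no difference $x_{k,\tau}-y_{l,\tau}$ equals $\pm1$. In this section, $\tau$ runs over the embeddings with $a_\tau b_\tau\neq0$. At such a $\tau$, put
\begin{align*}
s_\tau&=\#\{k:x_{k,\tau}>y_{b_\tau,\tau}\},& t_\tau&=\#\{l:y_{l,\tau}<x_{1,\tau}\},\\
s'_\tau&=\#\{k:x_{k,\tau}<y_{1,\tau}\},& t'_\tau&=\#\{l:y_{l,\tau}>x_{a_\tau,\tau}\}.
\end{align*}

\begin{thm}\label{thm-small}
The group $e\HH^i(X,\cV_\kappa)$ vanishes unless
$$d-\sum_\tau(a_\tau-s'_\tau)(b_\tau-t'_\tau)\ \leq\ i\ \leq\ \sum_\tau(a_\tau-s_\tau)(b_\tau-t_\tau).$$
\end{thm}

\begin{proof}
We first prove the upper bound, which we denote by $q$. Let $U\subset X$ be the open subset on which each $\cG_\tau$ has multiplicative rank at least $s_\tau$ and \'etale rank at least $t_\tau$. It is a union of Ekedahl--Oort strata of codimension at most $q$ \cite{Moonen}. These strata are smooth, and they are affine because $X$ is proper \cite{Boxer,GK}. The cohomology of a vector bundle with supports in a smooth affine stratum is concentrated in the degree equal to the codimension. Hence vector bundles on $U$ have no cohomology above degree $q$.

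At each $\tau$, consider the pair $(0,t_\tau)$ if $t_\tau>0$ and the pair $(a_\tau-s_\tau,b_\tau)$ if $s_\tau>0$. If the two coincide, take the pair once. These pairs are minimal for $\kappa$. The corresponding gaps are of the form $x-y$, so they are at least $2$. Let $\cW_1,\dots,\cW_r$ be the associated bundles, let $\cW$ be their tensor product, and let $\lambda$ be $\kappa$ minus the sum of the associated weights $\varpi$. Then $\lambda$ is dominant, and each of our pairs is the only minimal pair of its size for $\lambda$. By repeated use of Lemma \ref{lem-twist}(3),
$$e\HH^i(X,\cV_\kappa)\simeq e\HH^i(X,\cW\otimes\cV_\lambda).$$

Each of our pairs has the smallest possible first entry among the pairs of its size. So $\cW_h$ is a subbundle of the corresponding bundle $\cE_h$ for the Hodge filtration, and $\cW_h^{(p)}$ is a quotient of $\cE_h$ for the conjugate filtration. We obtain maps
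$$v_h:\cW_h\to\cE_h\to\cW_h^{(p)}.$$
Pull these two arrows back by a power of $\Fr$, and tensor them with $\cV_\lambda$ and with Frobenius twists of the other $\cW_{h'}$. By Lemmas \ref{lem-twist} and \ref{lem-conjugate}, both become $u$-equivalences, where $u\in\Sigma$ is given by the embedding and the size of the $h$-th pair. Hence, with $v=\bigotimes_hv_h$, all the transition maps of the system
$$\cW\otimes\cV_\lambda\xrightarrow{\ v\ }\cW^{(p)}\otimes\cV_\lambda\xrightarrow{\ v^{(p)}\ }\cW^{(p^2)}\otimes\cV_\lambda\to\cdots$$
induce isomorphisms on $e\HH^i$.

For the pair $(a_\tau-s_\tau,b_\tau)$, the map $v_h$ is the $s_\tau$-th exterior power of the Verschiebung $\cA_\tau\to\Fr^\star\cA_\tau$. For the pair $(0,t_\tau)$ we have $\cW_h\simeq\det\cD_\tau\otimes\bigwedge^{t_\tau}\cB_\tau^\vee$. Up to an isomorphism on the first factor, $v_h$ is then the $t_\tau$-th exterior power of the transpose of the Hasse--Witt map $\Fr^\star\cB_\tau\to\cB_\tau$. The stable ranks of these two maps are the multiplicative rank and the \'etale rank of $\cG_\tau$. So the composite of the first $n$ transition maps vanishes at every point of $Z=X\setminus U$. Its pullback by $\Fr^N$ has matrix entries in the $p^N$-th power of the ideal of $Z$.

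It follows that the colimit of the system has no local cohomology along $Z$. Its cohomology on $X$ thus agrees with its cohomology on $U$, and vanishes above degree $q$. For $i>q$ and large $N$, the map
$$\HH^i(X,\cW\otimes\cV_\lambda)\to\HH^i(X,\cW^{(p^N)}\otimes\cV_\lambda)$$
is therefore zero. Since it is an isomorphism on ordinary parts, the upper bound follows. Note that the vanishing of this map holds with any vector bundle in place of $\cV_\lambda$.

For the lower bound, use instead the pairs $(s'_\tau,0)$ and $(a_\tau,b_\tau-t'_\tau)$, when $s'_\tau>0$ and $t'_\tau>0$ respectively. These have the largest possible first entry. The roles of subbundle and quotient are exchanged, and we obtain maps
$$\HH^i(X,\cW^{(p^N)}\otimes\cV_\lambda)\to\HH^i(X,\cW\otimes\cV_\lambda)$$
which are isomorphisms on ordinary parts. Their Serre duals are maps in degree $d-i$ of the kind just studied. They are built from the $s'_\tau$-th exterior powers of the Verschiebung and the $t'_\tau$-th exterior powers of the transposed Hasse--Witt map. So they vanish for large $N$ when $d-i>\sum_\tau(a_\tau-s'_\tau)(b_\tau-t'_\tau)$.
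\end{proof}

\begin{coro}\label{coro-small}
Assume moreover that $q_0=0$, or that $\min(a_\tau,b_\tau)\leq1$ for all $\tau$. Then $e\RG(\fX,\cV_\kappa)$ is represented by a complex of finite free $\ocal$-modules placed in the degrees $q_0,\dots,q_0+l_0$.
\end{coro}

\begin{proof}
If $q_0=0$, then $x_{1,\tau}\geq y_{b_\tau,\tau}$ for all $\tau$. The product $(a_\tau-s_\tau)(b_\tau-t_\tau)$ is $1$ in case of equality and $0$ otherwise. So the upper bound of Theorem \ref{thm-small} is $l_0$.

If $a_\tau=1$, then $(a_\tau-s_\tau)(b_\tau-t_\tau)$ is the number of $l$ with $y_{l,\tau}\geq x_{1,\tau}$, and $(a_\tau-s'_\tau)(b_\tau-t'_\tau)$ is the number of $l$ with $y_{l,\tau}\leq x_{1,\tau}$. The case $b_\tau=1$ is symmetric. Summing over $\tau$, the two bounds of Theorem \ref{thm-small} are $q_0$ and $q_0+l_0$.
\end{proof}

\end{document}
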